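\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\Re}{\operatorname{Re}}
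\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Unitary Multimatrix Models with Complex Potentials]{Unitary Multimatrix Models with Complex Potentials: Zero-Free Regions and the Topological Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a unitary multimatrix model has a $1/N$ expansion to all orders whenever its potential, which may be complex, satisfies $\|V\|_1\le 1/(16\deg(V)^2)$. The partition function is then nonzero for every $N$, and we obtain the convergence at complex coupling asked for by Collins, Guionnet and Maurel-Segala. For real potentials it suffices that $\|V\|_1<1/(2\deg(V)^2)$, while the expansion can fail when $\|V\|_1=1/\deg(V)^2$. The proof has two parts: a maximum principle on the complexified group, and an estimate for the linearized Schwinger-Dyson operator in projective tensor norms.
\end{abstract}

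\maketitle

\tableofcontents

\section{Introduction}

\subsection{Gibbs ensembles}

\subsubsection{}
Let $B$ be a unital complex algebra with basis $1=b_0,b_1,\dots$, and let
\[
L=B*\C\langle u_1^{\pm1},\dots,u_m^{\pm1}\rangle .
\]
A \emph{monomial} is a reduced word in the $u_i^{\pm1}$ and the $b_j$. We write $\deg_i q$ for the number of letters $u_i^{\pm1}$ in a monomial $q$, and $\deg q=\sum_i\deg_iq$. For $V=\sum_qv_qq$, put $\|V\|_1=\sum_q|v_q|$, and let $\deg V$ be the largest degree occurring in $V$.

Fix a class $\cR$ of unital representations $\rho:B\to\operatorname{Mat}_N(\C)$, of varying dimension, which send each $b_j$ to a contraction. We assume that $\cR$ is closed under direct sums and unitary equivalence, and put $\|b\|_\cR=\sup_{\rho\in\cR}\|\rho(b)\|$. We call $V$ \emph{real} if $\Tr\rho(V)(\mathbf U)$ is real for all $\rho\in\cR$ and all unitary tuples $\mathbf U$. In the setting of \cite{GN}, the $\rho$ are $*$-representations, and potentials which are selfadjoint up to cyclic symmetry are real.

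\subsubsection{}
For $\rho\in\cR$ of dimension $N$, the partition function is the Haar integral
\[
Z_N^V=\int_{U(N)^m}e^{N\Tr\rho(V)(\mathbf U)}\,\mathrm d\mathbf U .
\]
If $Z_N^V\ne0$, the normalized integrand is a complex measure of mass one. Let $\W_{kN}^V(p_1,\dots,p_k)$ be the joint cumulant of the $\Tr\rho(p_j)$ under this measure. The renormalized cumulants are
\[
\tilde\W_{kN}^V(p_1,\dots,p_k)=N^{k-2}\W_{kN}^V(p_1,\dots,p_k)
=\frac{\partial^k}{\partial z_1\cdots\partial z_k}\Big|_{z=0}\frac{\log Z_N^{V+\sum z_jp_j}}{N^2}.
\]

\subsection{Earlier work}
Collins \cite{Col} proved that, if the normalized characters of $\rho_N$ converge pointwise, then each Taylor coefficient of $z\mapsto N^{-2}\log Z_N^{zV}$ at $0$ converges. Collins, Guionnet and Maurel-Segala \cite{CGM} proved that the function itself converges for real $V$ and small real $z$. They left convergence for complex $z$ as an open question.

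Guionnet and Novak \cite[Theorem 1]{GN} expanded the first $K$ cumulants to order $N^{-2(K-1)}$, for real $V$ of degree $D$ satisfying
\[
\|V\|_1<\frac7{66}\cdot\frac1{D\,2^{(K-1)D}\,12^{D}} .
\]
Buc-d'Alch\'e \cite{Buc} obtained a neighbourhood of $0$ independent of $K$, again for real potentials, and identified the coefficients as generating series of maps. For complex coupling, Novak \cite{Nov} proved nonvanishing and the full expansion for the Harish-Chandra-Itzykson-Zuber (HCIZ) and Br\'ezin-Gross-Witten integrals. His proof starts from the character expansions of these two integrals.

For Hermitian matrices, Parraud and Schnelli \cite{PS} give an expansion to all orders near the Gaussian potential. Jekel, Nikitopoulos and Parraud \cite{JNP} treat smooth convex potentials, under a bound on the interaction which becomes stricter with the number of terms.

\subsection{Main result}

\subsubsection{}
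We remove the reality hypothesis, and replace the exponential dependence on the degree by the correct power.

\begin{thm}\label{thm:main}
Suppose that $V=\sum_qv_qq$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $V$ is real and $\max_i\sum_q|v_q|\deg_i(q)\deg(q)<\frac12$;
\item[(b)] $V$ is arbitrary and $\|V\|_1\le\dfrac1{16\deg(V)^2}$.
\end{enumerate}
Then there is $N_0$ such that the following hold for all $k\ge1$, $h\ge0$ and $p_1,\dots,p_k\in L$.
\begin{enumerate}
\item For every $\rho\in\cR$ of dimension $N\ge N_0$, we have $Z_N^V\ne0$. Under \textup{(b)} this holds for every $N\ge1$.
\item For every such $\rho$ with $N\ge N_0$, writing $\sigma=N^{-1}\Tr\rho$, we have
\[
\Big|\tilde\W_{kN}^V(p_1,\dots,p_k)-\sum_{g=0}^h\frac{\tau_{kg}^{V,\sigma}(p_1,\dots,p_k)}{N^{2g}}\Big|\le\frac{C}{N^{2h+2}} .
\]
The coefficients depend on $\rho$ only through $\sigma$, are holomorphic in $V$, and satisfy the topological recursion \eqref{eq:TR}. Both the coefficients and $C$ are bounded independently of $\rho$ and $N$.
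\item Let $\rho_N\in\cR$ have normalized characters
\[
\sigma_N=\sum_{g=0}^h\sigma_gN^{-2g}+o(N^{-2h})
\]
in the dual of $(B,\|\cdot\|_\cR)$. Then $\tilde\W_{kN}^V(p_1,\dots,p_k)$ has an expansion of the same form, with coefficients independent of $N$.
\end{enumerate}
\end{thm}

Part (2) is the form of the expansion used in \cite[Remark 2]{GN} and in \cite{Buc,Nov}. It assumes nothing about the asymptotics of $\sigma$. In part (3) we ask for an expansion of $\sigma_N$ in norm, whereas \cite[Theorem 1]{GN} asks for one at each $b\in B$. Both (a) and (b) are special cases of an open condition, \emph{admissibility} (Definition \ref{def:adm}), under which we prove the expansions.

\subsubsection{}
Condition (a) holds for real $V$ with $\|V\|_1<1/(2\deg(V)^2)$. This radius is optimal up to a factor of two.

\begin{thm}\label{thm:sharp}
Let $B$ be the group algebra of $\mathbb Z/2\mathbb Z$ and $\cR$ the class of its $*$-representations. For each even $D\ge2$ there are a real $V$ of degree $D$ with $\|V\|_1=D^{-2}$, a sequence $\rho_N$ with convergent normalized characters, and $p\in L$, such that $\tilde\W_{5N}^V(p,\dots,p)$ is unbounded.
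\end{thm}

Thus the best constant in (a) lies in $[\frac12,1]$, and the best constant in (b) lies in $[\frac1{16},1]$. We do not determine these constants. We expect that the first equals $1$.

\subsection{The free energy}
Let $F_N^V=N^{-2}\log Z_N^V$, with the logarithm continued along the segment from $0$ to $V$. The last assertion below answers the question of \cite{CGM}.

\begin{cor}\label{cor:free}
Under \textup{(a)} or \textup{(b)}, parts \textup{(2)} and \textup{(3)} of Theorem \ref{thm:main} hold for $F_N^V$. If $\sigma_N$ merely converges pointwise on $B$, then $F_N^{zV}$ converges uniformly for $z$ in a complex neighbourhood of $[0,1]$. Under \textup{(b)} it converges uniformly for $|z|\le1$.
\end{cor}

We also show that the HCIZ integral has no zeros in the disc $|z|<1/16$. The constant $\varepsilon\in(0,2/27)$ in the main theorem of \cite{Nov} is not specified.

\subsection{Method}
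Concentration of measure is not available for a complex weight. We replace it by a maximum principle for the Langevin operator on a tube around $SU(N)^m$ in $SL_N(\C)^m$. Curvature pulls inwards at the boundary of the tube, and we ask that it dominate the drift. The constant $\frac12$ in (a) is the threshold of the Bakry-\'Emery criterion \cite{BE}, as used in lattice gauge theory in \cite{SZZ}.

Complex Langevin dynamics goes back to Parisi \cite{Par}. The principle that it gives correct answers when confined to a strip appears in \cite{GAS}, and positive representations of complex weights are studied in \cite{Sal}. Our contribution here is a confinement estimate which is uniform in $N$.

The expansion is then derived from the Schwinger-Dyson lattice, following the scheme of \cite{GN}. The $\ell^1$ norms used there are replaced by supremum norms on tubes, together with projective tensor norms of derivatives. Projective norms serve a similar purpose in \cite{JNP}.

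\subsection{Organization}
Section \ref{sec:prelim} fixes notation and defines admissible potentials. Section \ref{sec:zero} proves that the partition function does not vanish, and bounds all cumulants. Section \ref{sec:linear} estimates the linearized Schwinger-Dyson operator. Section \ref{sec:asymp} proves Theorem \ref{thm:main}. Section \ref{sec:cons} contains the proofs of Corollary \ref{cor:free} and Theorem \ref{thm:sharp}, and two examples.

\section{Preliminaries}\label{sec:prelim}

For matrices, $\tr$ is the normalized trace, $\|\cdot\|$ is the operator norm, $\|X\|_2^2=\tr X^*X$, and $\Re X=(X+X^*)/2$. We usually omit $\rho$ from the notation.

\subsection{Words and derivatives}
A \emph{word} is a product of letters $u_i^{\pm1}$ and constants $b$ with $\|b\|_\cR\le1$. It need not be reduced, and its degree is the number of letters $u_i^{\pm1}$.

Each occurrence $c$ of a letter $u_i^{\epsilon_c}$ in a word $q$ determines a cut, placed just after the letter if $\epsilon_c=1$ and just before it if $\epsilon_c=-1$. Let $q_{<c}$ and $q_{>c}$ be the two resulting pieces. Let $q_{cc'}$ be the piece read cyclically from the cut $c$ to the cut $c'$, with $q_{cc}=q_{>c}q_{<c}$. The noncommutative and cyclic derivatives of \cite{CGM,GN} are
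\[
\partial_iq=\sum_c\epsilon_c\,q_{<c}\otimes q_{>c},\qquad \D_iq=\sum_c\epsilon_c\,q_{cc},
\]
where $c$ runs over the occurrences of $u_i^{\pm1}$. We write
\[
(a\otimes b)\#x=axb,\qquad(a\otimes b)\#(x\otimes y)=ax\otimes yb,\qquad(a\otimes b)^\flat=b\otimes a .
\]
The derivative of $p$ along the curve $(A_ie^{tX_i})_i$ is $\sum_i\partial_ip\#X_i$. That of $\Tr p$ is $\sum_i\Tr((\D_ip)X_i)$.

Letting $c$ run over occurrences of $u_i^{\pm1}$ and $c'$ over occurrences of $u_l^{\pm1}$, we have
\begin{equation}\label{eq:dD}
\partial_l\D_iq=\sum_{c\ne c'}\epsilon_c\epsilon_{c'}\,q_{cc'}\otimes q_{c'c}
+\one_{i=l}\Big(\sum_{\epsilon_c=1}q_{cc}\otimes1+\sum_{\epsilon_c=-1}1\otimes q_{cc}\Big).
\end{equation}
Consequently
\begin{equation}\label{eq:sym}
\partial_l\D_ip-(\partial_i\D_lp)^\flat=\one_{i=l}\,(\D_ip\otimes1-1\otimes\D_ip).
\end{equation}
Similarly, with $\jmath(a\otimes b)=a\otimes1\otimes b$,
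\begin{equation}\label{eq:coass}
(\partial_l\otimes1)\partial_i-(1\otimes\partial_i)\partial_l=\one_{i=l}\,\jmath\,\partial_i,
\end{equation}
because the terms coming from two distinct letters cancel.

\subsection{Tubes}
A \emph{point} consists of $\rho\in\cR$ and a tuple $A=(A_1,\dots,A_m)$ of invertible matrices of the same dimension. We always write the polar decomposition as $A_i=U_ie^{H_i}$. The \emph{radius} of the point is $\max_i\|H_i\|$. Put
\[
\|p\|_{0,s}=\sup\{\|p(A)\|:\ A\text{ a point of radius at most }s\}.
\]
This is a submultiplicative seminorm, and it is at most $e^{sd}$ on a word of degree $d$.

The following curves stay inside a tube.

\begin{lem}\label{lem:curve}
Let $A=Ue^H$ be a matrix and let $X=-X^*$. In an orthonormal eigenbasis of $H$, with eigenvalues $h_a$, put $Y_{ab}=X_{ab}/(2\cosh\frac{h_a-h_b}2)$. Let $\hat X=e^{-H/2}Xe^{H/2}$. The curve $A_X(t)=Ue^{tY}e^He^{tY}$ has constant singular values, and
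\[
A_X(t)=A\exp\big(t\hat X+\tfrac{t^2}2C+O(t^3)\big),\qquad
C_{aa}=\sum_b|X_{ab}|^2\tanh\frac{h_a-h_b}2 .
\]
Moreover $C_{aa'}=0$ if the columns $a\neq a'$ of $X$ have disjoint supports.
\end{lem}

\begin{proof}
The matrix $Y$ is antihermitian. With $Y'=e^{-H}Ye^H$ we have $A_X(t)=Ae^{tY'}e^{tY}$ and $Y'+Y=\hat X$. So $C=[Y',Y]$, whose entries are
\[
C_{aa'}=\sum_bY_{ab}Y_{ba'}(e^{h_b-h_a}-e^{h_{a'}-h_b}).\qedhere
\]
\end{proof}

For Hermitian $H$ and real $t$, define
\[
K_H(t)=\tr\tanh\frac{t-H}2,\qquad\gamma_s=\frac{\tanh s}{2s}.
\]
By concavity, $\tanh(t/2)\ge\gamma_st$ for $0\le t\le2s$. Hence, if $\|H\|\le s$ and $\tr H=0$,
\begin{equation}\label{eq:K}
\pm K_H(\pm s)\ge s\gamma_s,\qquad\tr(HK_H(H))\ge\gamma_s\|H\|_2^2,\qquad\tr K_H(H)=0 .
\end{equation}
The last two statements follow by symmetrizing the double sum over eigenvalues.

\subsection{Admissible potentials}
For $V=\sum_qv_qq$, put
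\[
a_s(V)=\max_i\sum_q|v_q|\deg_i(q)\,e^{s\deg q},\qquad
\kappa_s(V)=\max_i\sum_q|v_q|\deg_i(q)\deg(q)\,e^{s\deg q}.
\]
Then $\|\D_iV\|_{0,s}\le a_s(V)$. If $V_0$ is real, then $\D_iV_0$ is antihermitian at unitary points. Differentiating along $(U_le^{tH_l})_l$ gives, at points of radius at most $s$,
\begin{equation}\label{eq:real}
\|\Re\D_iV_0(A)\|\le\kappa_s(V_0)\max_l\|H_l\|,\qquad
\|\Re\D_iV_0(A)\|_2\le\kappa_s(V_0)\max_l\|H_l\|_2 .
\end{equation}

\begin{definition}\label{def:adm}
A potential $V$ is \emph{admissible} if $V=V_0+V_1$ with $V_0$ real and, for some $r>0$,
\[
\kappa_r(V_0)<\gamma_r,\qquad2\gamma_r\,a_r(V_1)<r\big(\gamma_r-\kappa_r(V_0)\big)^2,\qquad\kappa_r(V)<\frac{3-e^{2r}}4 .
\]
\end{definition}

Under (a), take $V_1=0$ and $r$ small. Under (b), take $V_0=0$ and $r=0.4/D$, where $D=\deg V$. The second inequality then reads $a_r(V)<\frac14\tanh r$. It holds because $a_r(V)\le e^{0.4}/(16D)$, $\tanh r\ge\tanh(0.4)/D$, and $e^{0.4}/16<0.094<\frac14\tanh(0.4)$. Also $\kappa_r(V)<0.094<(3-e^{0.8})/4$. So (a) and (b) each imply admissibility.

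For admissible $V$ we fix $\delta\in(0,1)$ and put $R=r+\delta$ and $R'=r+3\delta$. We take $\delta$ so small that
\begin{gather}
2\gamma_r\big(a_R(V_1)+\delta\kappa_R(V_0)+2\delta\big)<r\big(\gamma_r-\kappa_r(V_0)\big)^2,\label{eq:d1}\\
s\kappa_s(V_0)+a_s(V_1)<s\gamma_s\quad\text{for }r\le s\le R',\label{eq:d2}\\
\kappa_{R'}(V)+2\delta<(3-e^{2R'})/4 .\label{eq:d3}
\end{gather}
These inequalities persist for $zV$ with $0\le z\le1$, and for nearby potentials in any finite-dimensional subspace of $L$. The constants in our final estimates are uniform on such a neighbourhood of the segment $[0,V]$.

\section{Nonvanishing of the partition function}\label{sec:zero}

\subsection{The special unitary group}
Let $Z^\circ(V)$ and $\E^\circ_V$ be the partition function and expectation obtained by integrating over $SU(N)^m$. A \emph{polynomial function} is a polynomial in the entries of the $A_i^{\pm1}$.

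\begin{thm}\label{thm:SU}
Let $V=V_0+V_1$ with $V_0$ real, and let $r>0$. Put $\gamma=\gamma_r$, $\kappa=\kappa_r(V_0)$ and $a=\max_i\|\D_iV_1\|_{0,r}$. Suppose that $\kappa<\gamma$ and $2\gamma a<r(\gamma-\kappa)^2$. Then $Z^\circ(V)\ne0$ for every $\rho\in\cR$. Moreover, for any vector-valued polynomial function $\phi$, the vector $\E^\circ_V\phi$ is a convex combination of values of $\phi$ at points of $SL_N(\C)^m$ of radius at most $r$.
\end{thm}

\begin{proof}
We may assume $N\ge2$. Let $r'=r(\gamma-\kappa)/(2\gamma)$, so that
\begin{equation}\label{eq:rprime}
a<(\gamma-\kappa)r',\qquad\kappa r'+2a<(\gamma-\kappa)r .
\end{equation}
Consider the compact set
\[
T=\{A\in SL_N(\C)^m:\ \|H_i\|\le r,\ \|H_i\|_2\le r'\text{ for all }i\}.
\]
On $T$ we have $\tr H_i=0$. Let $X$ run over an orthonormal basis of $\mathfrak{su}(N)^m$ for the inner product $N\sum_i\Tr X_i^*Y_i$, and view each $X$ as a holomorphic left-invariant vector field. With $S=N\Tr V$, put
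\[
\Omega=\sum_XX^2,\qquad\mathcal L=\Omega+\sum_X(XS)X .
\]

\emph{Step 1: the maximum principle.} Let $F$ be holomorphic on $SL_N(\C)^m$, and suppose that the maximum of $\Re F$ on $T$ is attained at $A$. We claim that $\Re\mathcal LF(A)\le0$.

In an eigenbasis of $H_i$, choose the basis of the $i$th factor to consist of $(E_{ab}-E_{ba})/\sqrt{2N}$, $\ii(E_{ab}+E_{ba})/\sqrt{2N}$ and diagonal matrices. The Casimir element is invariant under conjugation by $SL_N(\C)^m$, so $\Omega=\sum_X\hat X^2$. The matrices $C$ of Lemma \ref{lem:curve} add up to $K_{H_i}(H_i)$ in the $i$th factor. Writing $G_i=\D_iV(A)$, we obtain
\[
\mathcal LF(A)=\sum_X\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{0}F(A_X(t))+\frac{\mathrm d}{\mathrm dt}\Big|_0F(Ae^{tW}),
\]
where $W_i=-K_{H_i}(H_i)-G_i+\tr G_i$ is traceless. The curves $A_X$ lie in $T$. So it suffices to show that $Ae^{tW}\in T$ for small $t>0$.

The derivative of $\|H_i\|_2^2$ along this curve is $2\Re\tr(H_iW_i)$. If $\|H_i\|_2=r'$, then by \eqref{eq:K}, \eqref{eq:real} and \eqref{eq:rprime} it is at most
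\[
2r'(-\gamma r'+\kappa r'+a)<0.
\]
By first order perturbation theory, the eigenvalues of $H_i$ equal to $\pm r$ move with velocities $\Re\langle\xi,W_i\xi\rangle$, for suitable unit vectors $\xi$ with $H_i\xi=\pm r\xi$. For any such $\xi$,
\begin{equation}\label{eq:inward}
\pm\Re\langle\xi,W_i\xi\rangle\le-\gamma r+|\Re\langle\xi,G_i\xi\rangle|+|\Re\tr G_i| .
\end{equation}
The right side is at most $-\gamma r+(\kappa r+a)+(\kappa r'+a)<0$. This proves the claim. The claim also holds for the operator $\mathcal L_z$ associated with $zV$, for $0\le z\le1$.

\emph{Step 2: the Poisson equation.} On mean zero functions in $L^2(SU(N)^m)$, the operator $\sum_X(XS)X\Omega^{-1}$ is compact. By the Fredholm alternative, for all but finitely many $z\in[0,1]$ and every polynomial function $\phi$, there are $c\in\C$ and $F$ in the Sobolev space $H^2$ such that
\begin{equation}\label{eq:poisson}
\mathcal L_zF=\phi-c .
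\end{equation}
We show that $F$ extends holomorphically to $SL_N(\C)^m$.

Let $\cP_n$ be the space of polynomial functions of degree at most $n$, and let $\Pi_n$ be the projection onto its orthogonal complement. It commutes with every $X$. By the Peter-Weyl theorem, $-\Omega\ge\lambda_n$ on the range of $\Pi_n$, where $\lambda_n\to\infty$. Put $t_n=\|\nabla\Pi_nF\|_{L^2}$. Since $XS\in\cP_{\deg V}$, equation \eqref{eq:poisson} gives, for large $n$,
\[
\lambda_n^{1/2}t_n\le\|\Omega\Pi_nF\|_{L^2}\le C\,t_{n-\deg V}.
\]
Thus $\|\Pi_nF\|_{L^2}$ decays faster than any exponential.

Right translation by a point $A$ of radius $s$ has norm at most $e^{ns}$ on $\cP_n$, as one sees from its weights. Evaluation at the identity has norm $(\dim\cP_n)^{1/2}$, which grows polynomially in $n$. Hence $\sum_n(\Pi_{n-1}-\Pi_n)F$ converges locally uniformly on $SL_N(\C)^m$. This gives the extension, and \eqref{eq:poisson} continues to hold for it.

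\emph{Step 3: conclusion.} For $z$ as in Step 2, integration by parts gives $\int\phi\,e^{zS}=c\,Z^\circ(zV)$. Step 1 gives $\Re c\ge\min_T\Re\phi$. Multiplying \eqref{eq:poisson} by unimodular scalars, we also get $|c|\le\max_T|\phi|$. Therefore
\[
\Big|\int_{SU(N)^m}\phi\,e^{zS}\Big|\le|Z^\circ(zV)|\max_T|\phi| .
\]
By continuity this holds at $z=1$. If $Z^\circ(V)$ were zero, $e^S$ would be orthogonal to every polynomial function, which is impossible.

Letting $z\to1$ now gives $\Re\E^\circ_V\phi\ge\min_T\Re\phi$ for all scalar $\phi$. The convexity statement follows from the separating hyperplane theorem.
\end{proof}

\subsection{The centre}
The centre of $U(N)$ is flat, so it needs a separate argument. For $\theta\in\C^m$, let $V_\theta$ be obtained from $V$ by replacing $u_j$ with $e^{\ii\theta_j}u_j$.

\begin{lem}\label{lem:centre}
Suppose that $V_\theta$ satisfies the hypotheses of Theorem \ref{thm:SU}, with a fixed $r$, whenever $\max_j|\Im\theta_j|\le\delta$. Let $\alpha=\sum_j\|\D_jV\|_{0,r+\delta}$. Then
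\[
Z_N^V=\int_{[0,2\pi]^m}e^{\Phi(\theta)}\frac{\mathrm d\theta}{(2\pi)^m},\qquad
\Phi(\theta)=N^2\int_0^1\E^\circ_{zV_\theta}[\tr V_\theta]\,\mathrm dz .
\]
For real $\theta$, the function $\Phi$ differs from its mean by at most $2.6\,\alpha Ne^{-N\delta}\le\alpha/\delta$.
\end{lem}

\begin{proof}
We have $e^{\Phi(\theta)}=Z^\circ(V_\theta)$, which gives the integral formula. The function $\Phi$ is holomorphic in the strip. It has period $2\pi/N$ in each variable, since the scalar matrix $e^{2\pi\ii/N}$ lies in $SU(N)$. By Theorem \ref{thm:SU},
\[
|\partial\Phi/\partial\theta_j|=N^2|\E^\circ_{V_\theta}\tr\D_jV_\theta|\le N^2\alpha_j,\qquad\alpha_j=\|\D_jV\|_{0,r+\delta}.
\]
Fix the other variables at real values and write $\partial\Phi/\partial\theta_j=\sum_{n\ne0}c_ne^{\ii nN\theta_j}$. Parseval's identity on the two boundary lines gives
\[
\sum_{n>0}|c_{\pm n}|^2\le(N^2\alpha_je^{-N\delta})^2.
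\]
By the Cauchy-Schwarz inequality, $\Phi$ differs from its average over $\theta_j$ by at most
\[
\sum_{n\ne0}\frac{|c_n|}{|n|N}\le\frac{2\pi}{\sqrt6}\,\alpha_jNe^{-N\delta}.
\]
Now average over the variables one at a time.
\end{proof}

\begin{cor}\label{cor:allN}
Under \textup{(b)}, $Z_N^V\ne0$ for every $N\ge1$ and every $\rho\in\cR$.
\end{cor}

\begin{proof}
Let $D=\deg V$. For this proof only, take $V_0=0$, $r=0.6/D$ and $\delta=0.1/D$. Then $\alpha\le e^{0.7}/(16D)<0.126/D<\frac14\tanh r$, so Lemma \ref{lem:centre} applies. Since $\alpha/\delta<1.26<\pi/2$, the values of $e^\Phi$ on the real torus lie in one open half-plane.
\end{proof}

\subsection{Uniform boundedness}
From now on $V$ is admissible. Let $\cK$ be the closure, under pointwise convergence, of the convex hull of the traces $p\mapsto\tr p(A)$. Here $A$ runs over points of radius at most $r$ with $\det A_i=1$ for all $i$. By Theorem \ref{thm:SU}, the functional $\tau_N^\circ(p)=\E^\circ_V\tr p$ belongs to $\cK$. Put
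\[
\langle p\rangle=\|p\|_{0,R}+\max_i\|\D_ip\|_{0,R}.
\]

\begin{prop}\label{prop:bounds}
There are $N_0$ and $C$ such that, for all $\rho\in\cR$ of dimension $N\ge N_0$ and all $k\ge1$, we have $Z_N^V\ne0$ and
\[
|\tilde\W_{1N}^V(p)-\tau_N^\circ(p)|\le Ce^{-N\delta}\langle p\rangle,\qquad
|\tilde\W_{kN}^V(p_1,\dots,p_k)|\le C^kk!\prod_j\langle p_j\rangle .
\]
\end{prop}

\begin{proof}
Let $\langle P\rangle\le2\delta$ and $\max_j|\Im\theta_j|\le\delta$. Decompose $(V+P)_\theta$ into the real potential $(V_0)_{\Re\theta}$ and a remainder. The cyclic derivatives of the remainder have $\|\cdot\|_{0,r}$-seminorm at most $a_R(V_1)+\delta\kappa_R(V_0)+2\delta$. By \eqref{eq:d1}, Lemma \ref{lem:centre} applies to $V+P$. For large $N$ it gives
\[
Z_N^{V+P}=Z^\circ(V+P)\,e^{\mathcal E(P)},\qquad|\mathcal E(P)|\le CNe^{-N\delta},
\]
with $\mathcal E$ holomorphic on finite-dimensional subspaces. For $\langle P\rangle\le\delta$, Cauchy's estimate yields
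\[
|\tilde\W_{1N}^{V+P}(p)-\E^\circ_{V+P}\tr p|\le Ce^{-N\delta}\langle p\rangle .
\]
This proves the first bound. Together with Theorem \ref{thm:SU}, it also gives $|\tilde\W_{1N}^{V+P}(p)|\le C\langle p\rangle$. For the second bound, take $P=\sum_{j\ge2}z_jp_j$ and apply Cauchy's estimate on the polydisc $|z_j|\langle p_j\rangle\le\delta/k$.
\end{proof}

\section{The linearized Schwinger-Dyson operator}\label{sec:linear}

Let $G_i=\D_iV$. For $\tau\in\cK$, put $\sR_i=(1\otimes\tau)\partial_i$ and $\sR_i'=(\tau\otimes1)\partial_i$. The linearization of the first Schwinger-Dyson equation at $\tau$ is the map
\[
\sS_\tau:L^m\to L,\qquad\sS_\tau\mathbf f=\sum_i\big(\sR_if_i+\sR_i'f_i+G_if_i\big).
\]
Given a seminorm on $L$, we give $L\otimes L$ the projective tensor seminorm and $L^m$ the maximum seminorm, and use the same symbol for all three. Write $\D p=(\D_1p,\dots,\D_mp)$. The aim of this section is the following estimate.

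\begin{thm}\label{thm:linear}
There are submultiplicative seminorms $\|\cdot\|_{0,R}=\|\cdot\|_{(0)}\le\|\cdot\|_{(1)}\le\cdots$ on $L$, and constants $C_n$, such that $\|\partial_ip\|_{(n)}\le C_n\|p\|_{(n+1)}$ and the following holds. For a linear functional $\varphi$, let $[\varphi]_n$ be the best constant in
\[
|\varphi(p)|\le[\varphi]_n\|\D p\|_{(n)}.
\]
If $[\varphi]_n<\infty$, then for every $\tau\in\cK$,
\[
[\varphi]_n\le\delta^{-1}\sup\{|\varphi(\sS_\tau\mathbf f)|:\ \|\mathbf f\|_{(n)}\le1\}.
\]
\end{thm}

\subsection{Intertwining relations}
Fix $\tau\in\cK$, and define operators on $L$ by
\begin{gather*}
\Delta p=-\sum_i\big((\sR_i\otimes1+1\otimes\sR_i')\partial_ip\big)\#1,\qquad\sG p=-\sum_i\partial_ip\#G_i,\\
\sQ^{jk}p=\Delta p+\sG p-\sR_j'p+\sR_kp-p+\tfrac12\one_{j=k}\tau(p).
\end{gather*}
On a word,
\begin{equation}\label{eq:Delta}
\Delta q=-\deg(q)\,q-2\sum_{c<c'}\epsilon_c\epsilon_{c'}\,q_{<c}\,\tau(q_{cc'})\,q_{>c'},
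\end{equation}
where the sum is over pairs of letters with the same index $i$. Define $\sH$ on $L^m$ by
\[
(\sH\mathbf f)_l=\sQ^{ll}f_l-\sum_i\partial_iG_l\#f_i .
\]

\begin{lem}\label{lem:intertwine}
For $p\in L$,
\begin{equation}\label{eq:I1}
\begin{split}
\partial_l\sQ^{jk}p={}&(\sQ^{jl}\otimes1+1\otimes\sQ^{lk})\partial_lp-\sum_i\partial_ip\#(\partial_iG_l)^\flat\\
&+\tfrac12\one_{k=l}\,\sR_kp\otimes1+\tfrac12\one_{j=l}\,1\otimes\sR_j'p .
\end{split}
\end{equation}
If $\mathbf f$ belongs to $\mathcal C=\D L+\C^m$, then
\begin{equation}\label{eq:I2}
(\sH\mathbf f)_l=-\D_l\sS_\tau\mathbf f-\tfrac12\tau(f_l).
\end{equation}
In particular, $\sH$ preserves $\mathcal C$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:comm}
\partial_l\Delta=(\Delta\otimes1+1\otimes\Delta)\partial_l,\qquad
\Delta\D_l=-\D_l\sum_i(\sR_i+\sR_i')\D_i .
\end{equation}
Expand the first identity on a word using \eqref{eq:Delta}. The terms coming from $-\deg(q)q$ agree, and so do those involving three distinct letters. The remaining terms are multiples of $-2\epsilon_c\epsilon_{c'}\,q_{<c}\tau(q_{cc'})\otimes q_{>c'}$, for letters $c<c'$ of index $l$. The multiples on the left and on the right are, respectively,
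\begin{equation}\label{eq:signs}
\one_{\epsilon_c=1}-\one_{\epsilon_{c'}=-1}\quad\text{and}\quad\one_{\epsilon_{c'}=1}-\one_{\epsilon_c=-1}.
\end{equation}
These numbers are equal.

For the second identity, \eqref{eq:dD} shows that, modulo scalars and commutators,
\[
\sum_i(\sR_i+\sR_i')\D_iq\equiv\deg(q)q+2\sum_{c\ne c'}\epsilon_c\epsilon_{c'}\tau(q_{cc'})q_{c'c},
\]
with $c,c'$ of the same index. Apply $-\D_l$ and compare with $\Delta\D_lq$. Again only the terms involving exactly two letters need checking. They are multiples of $-2\epsilon_c\epsilon_{c'}\tau(q_{cc'})q_{c'c}$, and the multiples are the two numbers in \eqref{eq:signs}. This proves \eqref{eq:comm}.

Next, $\sG$ is the derivation which kills $B$ and sends $u_i$ to $-u_iG_i$. We have
\begin{equation}\label{eq:G}
\partial_l\sG p=(\sG\otimes1+1\otimes\sG)\partial_lp-\sum_i\partial_ip\#(\partial_iG_l)^\flat .
\end{equation}
Indeed, the difference of the two sides is a derivation in $p$ which kills $B$, and it vanishes on each $u_i$ by \eqref{eq:sym}.

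Applying $\tau$ to each of the three factors of \eqref{eq:coass} in turn gives
\begin{gather*}
\partial_l\sR_j'p=(\sR_j'\otimes1)\partial_lp-\one_{j=l}\,1\otimes\sR_j'p,\qquad
(\sR_l\otimes1-1\otimes\sR_l'-1)\partial_lp=0,\\
\partial_l\sR_kp=(1\otimes\sR_k)\partial_lp+\one_{k=l}\,\sR_kp\otimes1 .
\end{gather*}
Together with \eqref{eq:comm} and \eqref{eq:G}, these give \eqref{eq:I1}.

For \eqref{eq:I2}, we claim that on $\mathcal C$,
\[
-\D_l\sS_\tau\mathbf f=(\Delta+\sG)f_l-\sum_i\partial_iG_l\#f_i,\qquad(\sR_l-\sR_l')f_l=f_l-\tau(f_l).
\]
If $\mathbf f=\D p$, then $\sum_iG_if_i\equiv-\sG p$ modulo commutators. The first formula then follows from \eqref{eq:comm} and from \eqref{eq:G}, to which we apply the map $a\otimes b\mapsto ba$. If $\mathbf f$ is scalar, the first formula reduces to $\D_lG_i=\partial_iG_l\#1$, which follows from \eqref{eq:sym}. The second formula is trivial for scalars, and for gradients it is obtained by applying $1\otimes\tau$ to \eqref{eq:sym}. The two formulas imply \eqref{eq:I2}.
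\end{proof}

\subsection{Growth rates}
An operator $\sA$ on a seminormed space has \emph{rate at most $\omega$} if, for each $p$,
\[
\|p+t\sA p\|\le(1+\omega t)\|p\|+o(t)\qquad(t\downarrow0).
\]
It is \emph{tame} if there is $t_0>0$ such that $\sum_nt^n\|\sA^np\|/n!<\infty$ for all $p$ and all $t<t_0$. The next lemma is a standard argument with analytic vectors.

\begin{lem}\label{lem:semigroup}
Let $\sA,\sA'$ be tame, with rates at most $\omega,\omega'$. Then $\sA\otimes1+1\otimes\sA'$ has rate at most $\omega+\omega'$ in the projective seminorm. If $\omega<0$, then $\|\varphi\|\le|\omega|^{-1}\|\varphi\circ\sA\|$ for every bounded functional $\varphi$.
\end{lem}

\begin{proof}
Let $p_n(t)=\sum_{j\le n}t^j\sA^jp/j!$. The right derivative of $\|p_n(t)\|$ is at most $\omega\|p_n(t)\|+t^n\|\sA^{n+1}p\|/n!$. By Gronwall's lemma, for small $t\ge0$ the series $e^{t\sA}$ defines an operator on the completion, of norm at most $e^{\omega t}$. It satisfies $e^{t\sA}p=p+t\sA p+O(t^2)$ for each $p$ in the original space.

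The first claim follows by expanding $e^{t\sA}\otimes e^{t\sA'}$ on a fixed tensor. For the second, we may assume that $\varphi\circ\sA$ is bounded. Then
\[
\varphi(p)=\varphi(e^{t\sA}p)-\int_0^t(\varphi\circ\sA)(e^{s\sA}p)\,\mathrm ds,
\]
so that $(1-e^{\omega t})\|\varphi\|\le(1-e^{\omega t})|\omega|^{-1}\|\varphi\circ\sA\|$.
\end{proof}

The operators $\sQ^{jk}$ and $\sH$ are tame for any seminorm which is at most $e^{R'd}$ on words of degree $d$. To see this, give a word of degree $d$ the weight $\Lambda^d$, where $\Lambda=2e^{R'}$. Each operator maps such a word to a combination of words of degree at most $d+\deg V$, of total weight at most $C(d+1)\Lambda^d$. For $\Delta$ this holds because at most $2d$ pairs in \eqref{eq:Delta} have $\deg q_{cc'}=n$, and each has $|\tau(q_{cc'})|\le(\Lambda/2)^n$. For the other terms it is immediate. So the $n$th iterate has weight at most $C^n\Lambda^d\prod_{j<n}(d+1+j\deg V)$, which gives a $t_0$ independent of $d$.

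\begin{lem}\label{lem:base}
Let $r\le s\le R'$. Then $\sQ^{jk}$ has rate at most $-(3-e^{2s})/4$ for $\|\cdot\|_{0,s}$. For $s'>s$, the operators $\sR_i$ and $\sR_i'$ have norm at most $1/(s'-s)$ from $\|\cdot\|_{0,s'}$ to $\|\cdot\|_{0,s}$.
\end{lem}

\begin{proof}
The right derivative of $\|p+tf\|_{0,s}$ at $t=0$ is a convex continuous function of $f$. Also $\sQ^{jk}p$, $\sR_ip$ and $\sR_i'p$ are affine functions of finitely many values of $\tau$. We may therefore assume that $\tau(p)=\tr p(A')$ for a single point $A'$, of dimension $N'$, with $\|H_i'\|\le r$ and $\tr H_i'=0$.

Let $A$ be a point of radius at most $s$, acting on a space $\cH$. All error terms below are uniform in $A$ and in its dimension. Let $A'$ act on the first factor of $\cH'=\C^{N'}\otimes\C^{N'}\otimes\cH$. Let $\tilde A$ be the direct sum point on $\cH\oplus(\cH')^{\oplus m}$, and let $\Pi$ be the projection onto $\cH$. Let $\iota_i$ be the partial isometry which maps $\cH$ into the $i$th copy of $\cH'$ by
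\[
\xi\mapsto N'^{-1/2}\sum_be_b\otimes e_b\otimes\xi .
\]
Then $\iota_i^*p(\tilde A)\iota_l=\one_{i=l}\tau(p)\Pi$. In particular,
\[
\sR_ip(A)=\Pi(\partial_ip(\tilde A)\#\iota_i^*)\iota_i,\qquad
\sR_i'p(A)=\iota_i^*(\partial_ip(\tilde A)\#\iota_i)\Pi .
\]
Replacing $\tilde A_i$ by $\tilde A_ie^{\zeta\iota_i}$ or $\tilde A_ie^{\zeta\iota_i^*}$ increases the radius by at most $|\zeta|$. So Cauchy's estimate proves the second assertion.

\emph{The second order terms.} Apply Lemma \ref{lem:curve} to each $\tilde A_i$, with $X_i=\iota_i-\iota_i^*$. This gives a curve $\tilde A(t)$ of points of radius at most $s$. The corresponding matrices satisfy $\|Y_i\|\le\frac12$ and $\Pi C_i\Pi=K_{H_i'}(H_i)$. The $\hat X_i$ exchange $\cH$ and $\cH^\perp$. As operators on $\cH$,
\begin{gather*}
\Pi\hat X_i\,p(\tilde A)\hat X_l\Pi=-\one_{i=l}\tau(p),\\
\Pi\hat X_i^*\hat X_i\Pi=\tr(e^{-H_i'})e^{H_i},\qquad\Pi\hat X_i\hat X_i^*\Pi=\tr(e^{H_i'})e^{-H_i}.
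\end{gather*}
Consider
\[
F(t)=\Pi\,e^{t\hat X_j/2}\,p(\tilde A(t))\,e^{-t\hat X_k/2}\,\Pi .
\]
Then $F(0)=p(A)$ and $F'(0)=0$. In $F''(0)$, differentiating the middle factor twice gives $\Delta p+\sum_i\partial_ip\#K_{H_i'}(H_i)$. Differentiating it once gives $-\sR_j'p+\sR_kp$. Differentiating only the outer factors gives $-\frac12p+\frac12\one_{j=k}\tau(p)$. Hence
\begin{equation}\label{eq:split}
(\sQ^{jk}+\tfrac12)p(A)=F''(0)+\sum_i\partial_ip(A)\#W_i,\qquad W_i=-K_{H_i'}(H_i)-G_i(A).
\end{equation}

By convexity, $\tr e^{\pm H_i'}\le\cosh s$. So each of $\|\Pi e^{t\hat X_j/2}\|^2$ and $\|e^{-t\hat X_k/2}\Pi\|^2$ is at most $1+\frac{t^2}4(e^s\cosh s-1)+O(|t|^3)$. It follows that, for $t>0$,
\begin{equation}\label{eq:second}
\|p(A)+tF''(0)\|\le\Big(1+t\,\frac{e^{2s}-1}4\Big)\|p\|_{0,s}+O(t^{3/2}).
\end{equation}

\emph{The drift.} We show that $Ae^{tW}$ has radius at most $s$ for $0\le t\le t_1$, with $t_1$ independent of $A$. By \eqref{eq:K}, \eqref{eq:real} and \eqref{eq:d2}, there is a fixed $\beta>0$ such that
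\[
\pm K_{H_i'}(\pm s)\ge\|\Re G_i(A)\|+\beta.
\]
For a unit vector $\xi$, put $y=\|(s-H_i)\xi\|$. Then $\|A_i\xi\|^2\le e^{2s}-cy^2$ for some fixed $c>0$. Both $(e^{2H_i}-e^{2s})\xi$ and $(K_{H_i'}(H_i)-K_{H_i'}(s))\xi$ are $O(y)$. Therefore
\[
\|A_ie^{tW_i}\xi\|^2\le e^{2s}-cy^2-2te^{2s}\beta+Cty+Ct^2,
\]
which is at most $e^{2s}$ for small $t$, uniformly in $y$. The same argument, with $-H_i$ and $-W_i^*$, bounds the adjoint of the inverse. Hence
\begin{equation}\label{eq:first}
\Big\|p(A)+t\sum_i\partial_ip(A)\#W_i\Big\|\le\|p\|_{0,s}+O(t^2).
\end{equation}
Average \eqref{eq:second} and \eqref{eq:first}, each at time $2t$, and take the supremum over $A$. By \eqref{eq:split}, the operator $\sQ^{jk}+\frac12$ has rate at most $(e^{2s}-1)/4$.
\end{proof}

\subsection{Higher seminorms}
Put $\kappa=\kappa_{R'}(V)$, $\delta_n=2^{-n}\delta$ and $\eta_n=4^{-n-1}\delta\,\delta_{n+1}$. We define $\|\cdot\|_{n,s}$ for $R\le s\le R+\delta_n$ recursively, by
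\[
\|p\|_{n+1,s}=\|p\|_{n,s+\delta_{n+1}}+\eta_n\sum_l\|\partial_lp\|_{n,s}.
\]
These seminorms do not depend on $\tau$.

\begin{lem}\label{lem:higher}
For each $n$, with $s<s'$ in $[R,R+\delta_n]$ in \textup{(ii)}, the following hold.
\begin{enumerate}
\item[(i)] The seminorm $\|\cdot\|_{n,s}$ is submultiplicative, increases with $s$, and equals $\|\cdot\|_\cR$ on $B$. Moreover $\|u_i^{\pm1}\|_{n,s}\le e^{s+2\delta-2\delta_n}\le e^{R'}$.
\item[(ii)] The operators $\sR_i,\sR_i'$ have norm at most $2^n/(s'-s)$ from $\|\cdot\|_{n,s'}$ to $\|\cdot\|_{n,s}$.
\item[(iii)] Each $\sQ^{jk}$ has rate at most $-(\kappa+\delta+\delta_n)$ for $\|\cdot\|_{n,s}$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $n=0$ follows from Lemma \ref{lem:base} and \eqref{eq:d3}. Assume the lemma for $n$. Then (i) for $n+1$ follows from the Leibniz rule and $\eta_n\le\delta_{n+1}$. Statement (ii) follows from the formulas for $\partial_l\sR_k$ and $\partial_l\sR_j'$ in the proof of Lemma \ref{lem:intertwine}.

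For (iii), write $c_n=\kappa+\delta+\delta_n$. By (i) and the definition of $\kappa$,
\begin{equation}\label{eq:hess}
\max_i\sum_l\|\partial_iG_l\|_{n,s}\le\kappa,\qquad\max_l\sum_i\|\partial_iG_l\|_{n,s}\le\kappa .
\end{equation}
We estimate the terms of \eqref{eq:I1} by Lemma \ref{lem:semigroup}, by \eqref{eq:hess}, and by (ii), respectively. This gives
\[
\sum_l\|\partial_l(p+t\sQ^{jk}p)\|_{n,s}\le(1-2c_nt+\kappa t)\sum_l\|\partial_lp\|_{n,s}+\frac{2^nt}{\delta_{n+1}}\|p\|_{n,s+\delta_{n+1}}+o(t).
\]
Now $-2c_n+\kappa\le-c_n$ and $2^n\eta_n/\delta_{n+1}\le\delta_{n+1}$. So the rate for $\|\cdot\|_{n+1,s}$ is at most $-c_n+\delta_{n+1}=-c_{n+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}
Take $\|\cdot\|_{(n)}=\|\cdot\|_{n,R}$ and $C_n=\eta_n^{-1}$. By Lemma \ref{lem:higher}(iii) and \eqref{eq:hess}, the operator $\sH$ has rate at most $-\delta$ on $\mathcal C$.

Let $\mathbf f=\D p+\mathbf a$ with $\mathbf a\in\C^m$. Evaluate $\tr f_l$ at the scalar points $u_j=e^{\ii\theta_j}$ and average over $\theta$. The contribution of $\D_lp$ is a derivative in $\theta_l$, so the average is $a_l$. Hence $|a_l|\le\|f_l\|_{(n)}$, and $\|\D p\|_{(n)}\le2\|\mathbf f\|_{(n)}$.

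If $[\varphi]_n<\infty$, it follows that $\hat\varphi(\D p+\mathbf a)=\varphi(p)$ is a well defined bounded functional on $\mathcal C$, with $[\varphi]_n\le\|\hat\varphi\|$. By \eqref{eq:I2}, we have $\hat\varphi\circ\sH=-\varphi\circ\sS_\tau$ on $\mathcal C$. The theorem now follows from Lemma \ref{lem:semigroup}. \qed

\section{Asymptotic analysis of the Schwinger-Dyson lattice}\label{sec:asymp}

\subsection{The equations}
Let $\rho_M\in\cR$ have dimension $M$ and normalized character $\sigma_M$, where $M$ runs over an infinite set of integers $M\ge N_0$. Write $x=M^{-2}$ and $w_k=\tilde\W_{kM}^V$.

Invariance of Haar measure gives $\E[\tr\otimes\tr(\partial_ip)+\tr(G_ip)]=0$ for any potential with nonzero partition function. Differentiating in the potential yields the lattice equations of \cite[Section 4]{GN}. With $I=\{2,\dots,k\}$ and $p_J=(p_j)_{j\in J}$, they read
\begin{equation}\label{eq:SD}
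\begin{split}
\sum_{J\subseteq I}\big(w_{|J|+1}(\cdot,p_J)\otimes w_{k-|J|}(\cdot,p_{I\setminus J})\big)(\partial_ip)+w_k(G_ip,p_I)&\\
{}+\sum_{j\in I}w_{k-1}((\D_ip_j)p,p_{I\setminus j})+x\,w_{k+1}(\partial_ip,p_I)&=0 .
\end{split}
\end{equation}
Substituting $w_k=\sum_g\tau_{kg}x^g$, with $\tau_{k,-1}=0$, gives the topological recursion
\begin{equation}\label{eq:TR}
\begin{split}
\sum_{J\subseteq I}\sum_{f=0}^g\big(\tau_{|J|+1,f}(\cdot,p_J)\otimes\tau_{k-|J|,g-f}(\cdot,p_{I\setminus J})\big)(\partial_ip)+\tau_{kg}(G_ip,p_I)&\\
{}+\sum_{j\in I}\tau_{k-1,g}((\D_ip_j)p,p_{I\setminus j})+\tau_{k+1,g-1}(\partial_ip,p_I)&=0 .
\end{split}
\end{equation}

We say that a family of multilinear forms on $L$ is $O(\lambda_M)$ if, for some $n$ and $C$, it is bounded by $C\lambda_M\prod_j\|p_j\|_{(n)}$. Such bounds are preserved, with a larger $n$, by the operations in \eqref{eq:SD} and by composition with $\sS_\tau$. Proposition \ref{prop:bounds} gives
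\begin{equation}\label{eq:apriori}
w_k=O(1),\qquad w_1=\tau_M^\circ+O(x).
\end{equation}

Let $\ev:L\to B$ be the homomorphism which fixes $B$ and sets every $u_i$ equal to $1$. Joining a unitary tuple $\mathbf U$ to the identity gives
\[
|\tr p(\mathbf U)-\sigma_M(\ev p)|\le\pi m\|\D p\|_{(0)}.
\]
For fixed $M$, the functional $w_k(\cdot,p_I)$ integrates $\tr p$ against a finite complex measure. This measure has mass one if $k=1$ and mass zero otherwise. Therefore
\begin{equation}\label{eq:finite}
[w_1-\sigma_M\circ\ev]_n<\infty,\qquad[w_k(\cdot,p_I)]_n<\infty\quad(k\ge2).
\end{equation}

\subsection{The induction}

\begin{thm}\label{thm:induction}
Let $V$ be admissible, let $h\ge0$, and let $x\le\lambda_M\le C$ with $\lambda_M\to0$. Suppose that
\[
\sigma_M=\sum_{g\le h}\sigma_gx^g+O(\lambda_Mx^h)
\]
in the dual of $(B,\|\cdot\|_\cR)$. Then, for every $k$,
\[
w_k=\sum_{g\le h}\tau_{kg}x^g+O(\lambda_Mx^h),
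\]
where the $\tau_{kg}=O(1)$ are independent of $M$. The implied constants depend only on $V$, $k$, $h$, the norms of the $\sigma_g$, and the constants in the hypothesis.
\end{thm}

\begin{proof}
We use induction on $h$ and, for fixed $h$, on $k$.

\emph{The case $h=0$, $k=1$.} Let $w,w'$ be the functionals $w_1$ in dimensions $M,M'$. Put $\bar w=(w+w')/2$ and $\bar\tau=(\tau_M^\circ+\tau_{M'}^\circ)/2\in\cK$. Then
\[
w\otimes w-w'\otimes w'=(w-w')\otimes\bar w+\bar w\otimes(w-w').
\]
Subtracting the two equations \eqref{eq:SD} with $k=1$, and using \eqref{eq:apriori}, we find
\[
(w-w')\circ\sS_{\bar\tau}=O(\lambda_M+\lambda_{M'}).
\]
The same bound holds for $\varphi=w-w'-(\sigma_M-\sigma_{M'})\circ\ev$ in place of $w-w'$. By \eqref{eq:finite} and Theorem \ref{thm:linear}, $[\varphi]_n\le C(\lambda_M+\lambda_{M'})$ for some $n$.

Thus $w_1$ converges to a limit $\tau=\tau_{10}$, and
\begin{equation}\label{eq:firstorder}
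[w_1-\tau-(\sigma_M-\sigma_0)\circ\ev]_n\le C\lambda_M .
\end{equation}
In particular $w_1=\tau+O(\lambda_M)$. By \eqref{eq:apriori}, $\tau$ belongs to $\cK$ and satisfies $\tau\otimes\tau(\partial_ip)+\tau(G_ip)=0$. We write $\sS=\sS_\tau$.

\emph{The remaining cases.} If $h\ge1$, the hypothesis holds at order $h-1$ with $\lambda_M=x$. So by induction every $w_{k'}$ has an expansion with error $O(x^h)$. For $h=0$ this last statement is \eqref{eq:apriori}. For $k'<k$, the expansion of $w_{k'}$ is known with error $O(\lambda_Mx^h)$.

If $k=1$, so that $h\ge1$, equation \eqref{eq:SD} becomes
\[
(w_1-\tau)(\sS\mathbf f)=-\sum_i\big((w_1-\tau)\otimes(w_1-\tau)+xw_2\big)(\partial_if_i).
\]
In this case put $\varphi_M=w_1-\tau-(\sigma_M-\sigma_0)\circ\ev$.

If $k\ge2$, put $\varphi_M=w_k(\cdot,p_I)$. In the terms $J=\emptyset$ and $J=I$ of \eqref{eq:SD}, write $w_1=\tau+(w_1-\tau)$. This expresses $\varphi_M\circ\sS$ as a sum of three kinds of terms: products of $w_1-\tau$ with $w_k$, terms involving only $w_{k'}$ with $k'<k$, and $xw_{k+1}$.

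The factor $w_1-\tau$ is $O(\lambda_M)$ if $h=0$, and its expansion starts at order $x$ if $h\ge1$. So in all cases
\[
\varphi_M\circ\sS=\sum_{g\le h}\psi_gx^g+O(\lambda_Mx^h),
\]
with $\psi_g=O(1)$ independent of $M$. Fix $n$ large enough for these bounds. By \eqref{eq:finite} and \eqref{eq:firstorder}, $[\varphi_M]_n<\infty$.

Let $g\le h$, and suppose that for each $f<g$ we have found $\varphi^{(f)}$ with $[\varphi^{(f)}]_n<\infty$ and $\varphi^{(f)}\circ\sS=\psi_f$. The composition of
\[
x^{-g}\Big(\varphi_M-\sum_{f<g}\varphi^{(f)}x^f\Big)
\]
with $\sS$ is $\psi_g+O(\lambda_M)$. By Theorem \ref{thm:linear}, this sequence is Cauchy for $[\cdot]_n$. Its limit $\varphi^{(g)}$ satisfies $\varphi^{(g)}\circ\sS=\psi_g$.

Applying Theorem \ref{thm:linear} once more, to each $\varphi^{(g)}$ and to the remainder, gives
\[
\varphi^{(g)}=O(1),\qquad\varphi_M=\sum_{g\le h}\varphi^{(g)}x^g+O(\lambda_Mx^h).
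\]
For $k\ge2$ all these bounds are proportional to $\prod_{j\in I}\|p_j\|_{(n)}$. This is the required expansion of $w_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (1) follows from Proposition \ref{prop:bounds} and Corollary \ref{cor:allN}. Part (3) is Theorem \ref{thm:induction}.

For part (2), fix $\rho$ of dimension $N\ge N_0$, and apply Theorem \ref{thm:induction} to the representations $\rho^{\oplus j}$, $j\ge1$. Their normalized characters all equal $\sigma$. So the hypothesis holds for every $h$, with $\lambda_M=x$ and with constants independent of $\rho$. Taking $j=1$ gives the stated estimate.

If two representations have the same normalized character, we can interlace their multiples in a single sequence. Hence they have the same coefficients. The recursion \eqref{eq:TR} follows from \eqref{eq:SD}. Finally, $\tau_{kg}$ is the limit of $x^{-g}(w_k-\sum_{f<g}\tau_{kf}x^f)$, locally uniformly in $V$. So it is holomorphic in $V$, by induction on $g$. \qed

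\section{Consequences of the main result}\label{sec:cons}

\subsection{The free energy: proof of Corollary \ref{cor:free}}
We have
\[
F_N^V=\int_0^1\tilde\W_{1N}^{zV}(V)\,\mathrm dz,
\]
and our expansions are uniform for $z\in[0,1]$. This proves the first assertion.

By Proposition \ref{prop:bounds}, the functions $z\mapsto F_N^{zV}$ are holomorphic and uniformly bounded, for large $N$, on a fixed convex neighbourhood of $[0,1]$. Under (b), this neighbourhood can be taken to contain the closed unit disc. If $\sigma_N$ converges pointwise, their Taylor coefficients at $0$ converge by the theorem of Collins \cite{Col} recalled in the introduction. Vitali's theorem completes the proof. \qed

\subsection{Optimality: proof of Theorem \ref{thm:sharp}}
Let $b$ generate $\mathbb Z/2\mathbb Z$, and let $\rho_N(b)=1-2e_1e_1^*$. Then $\tr\rho_N(b)\to1$. Take $m=1$ and
\[
p=bubu^{-1},\qquad V=-(-1)^{D/2}D^{-2}\,p^{D/2}.
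\]
This potential is selfadjoint up to cyclic symmetry.

Write $y=|U_{11}|^2=\sin^2\vartheta$, with $0\le\vartheta\le\pi/2$. The matrix $p(U)$ is a product of two reflections, with eigenvalues $-e^{\pm2\ii\vartheta}$ and $N-2$ ones. Thus
\[
\Tr p=N-4+4y,\qquad\Tr V=\text{const}+v(y),\qquad v(y)=\frac2{D^2}(1-\cos D\vartheta).
\]
Under Haar measure, $y$ has density $(N-1)(1-y)^{N-2}$. Under the Gibbs measure its density is therefore proportional to $e^{(N-2)\psi(y)+2v(y)}$, where $\psi(y)=2\log\cos\vartheta+v(y)$.

Since $2\log\cos\vartheta\le-\vartheta^2-\vartheta^4/6$ and $v\le\vartheta^2$, we have $\psi(y)\le-y^2/6$. Near $0$,
\[
\psi(y)=-\Big(\frac16+\frac{D^2}{12}\Big)y^2+O(y^3).
\]
By dominated convergence, all moments of $\sqrt N\,y$ converge to those of a positive multiple of $|\mathcal N|$, where $\mathcal N$ is a standard Gaussian.

The fifth cumulant of $|\mathcal N|$ is $\mu(24\mu^4-20\mu^2+3)$, with $\mu^2=2/\pi$. It is nonzero, because $\pi$ is transcendental. Hence, for some $c\ne0$,
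\[
\tilde\W_{5N}^V(p,\dots,p)\sim c\,N^3N^{-5/2}=c\sqrt N .
\]
This proves the theorem. \qed

\subsection{The HCIZ integral}

\begin{prop}
For every $N\ge1$, all $N\times N$ contractions $b,b'$, and all complex $z$ with $|z|<1/16$,
\[
\int_{U(N)}e^{zN\Tr(bUb'U^{-1})}\,\mathrm dU\ne0 .
\]
\end{prop}

\begin{proof}
The integrand is invariant under the centre, so we may integrate over $SU(N)$. We follow the proof of Theorem \ref{thm:SU}, with $e^{2r}=3$ and with the constraint on $\|H\|_2$ omitted. Here
\[
G=z\,(b'A^{-1}bA-A^{-1}bAb')
\]
is traceless. If $\xi$ is a unit vector with $H\xi=\pm r\xi$, then $\|A\xi\|=e^{\pm r}$ and $\|(A^{-1})^*\xi\|=e^{\mp r}$. So $|\langle\xi,G\xi\rangle|\le|z|(1+e^{2r})=4|z|$. Since $r\gamma_r=\frac14$, the right side of \eqref{eq:inward} is negative. The rest of the proof is unchanged.
\end{proof}

\subsection{Lattice gauge theory}
The hypotheses of Theorem \ref{thm:SU} involve neither $N$ nor $m$. Consider the Wilson action on a finite subgraph of $\mathbb Z^d$, $d\ge2$. It has one variable for each edge, and
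\[
V=\frac\beta2\sum_P(u_P+u_P^{-1}),
\]
where $u_P$ is the product of the variables around the plaquette $P$. Each edge lies in at most $2(d-1)$ plaquettes, so $a_{1/4}(V)\le2e(d-1)|\beta|$. This is less than $\frac14\tanh\frac14$ when $|\beta|\le1/(90(d-1))$. Hence the $SU(N)$ partition function has no complex zeros in this disc, for any $N$ and any volume.

For real $\beta$, condition (a) holds when $|\beta|<1/(16(d-1))$, which is the strong coupling range of \cite{SZZ}. Throughout this range, Theorem \ref{thm:main} gives the $1/N$ expansion of the $U(N)$ theory to all orders, with constants that may depend on the volume.

\end{document}
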